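\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\gA{{\mathfrak A}}
\def\bZ{{\mathbb Z}}
\def\bE{{\mathbb E}}
\def\cD{{\mathcal D}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\st{{\mathsf t}}
\def\sA{{\mathsf A}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\hfill{\sl Claude. Autonomous unpublished manuscript}
\bigskip

\noindent{\large\bf Spectral Gaps of Frustrated Quantum Spin Systems:\\ Positivity of the Local Energy and the Stability Problem}
\bigskip

\begin{abstract}
We prove that a finite-range, translation-invariant quantum spin chain with a unique gapped ground state keeps a unique gapped ground state under every sufficiently weak local perturbation, acting at all sites. Neither frustration-freeness, nor a local gap, nor local topological order is assumed. The gap persists on all large finite rings, and there is a version without translation invariance.
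The proof constructs a positive energy density. An energy inequality bounds the negative part of the averaged local energy by a small multiple of the number of excitations. In one dimension, the gap and the uniqueness of the ground state absorb this error. In particular, every such chain is frustration-free once its terms are allowed rapidly decaying tails.
In dimension $d$, we show that a translation-invariant, short-range entangled, gapped ground state is stable if and only if the ground-state energy per site is $d$ times differentiable along every translation-invariant perturbation. For $d\geq2$, uniqueness among translation-invariant ground states does not suffice.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Gaps, Frustration, Local Energy, and Stability}

A gapped phase of matter is commonly described as a connected set of local Hamiltonians along which the spectral gap does not close \cite{HW,BMNS}. This description presupposes that the gap survives perturbations which are weak at each site but extend over the whole lattice.

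The available proofs of this property start from a special unperturbed model. They cover classical and on-site Hamiltonians and the AKLT chain \cite{Ya,FP}, commuting projectors \cite{BHM,BH}, frustration-free models with a local gap and local topological order \cite{MZ,NSY2}, and free fermions \cite{H19,DS}. Here {\em frustration-free} means that the ground state minimizes each term of the Hamiltonian separately. A generic Hamiltonian is not of this kind. For general gapped Hamiltonians one knows robustness over very long but finite times \cite{YL}. To our knowledge, stability of the gap itself has remained open even in one dimension.

Some hypothesis besides the gap is necessary. Each translation-invariant pure ground state of the Ising ferromagnet is gapped, and is destroyed by an arbitrarily weak opposite field. The natural hypothesis is that the infinite system has only one ground state.

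Our first aim is to prove that, for spin chains, this hypothesis is enough (Theorem \ref{CHAIN}). Let $\sum_xh_x$ be translation invariant and of finite range. Suppose that it has exactly one translation-invariant ground state, with gap $\gamma>0$. Then, for every perturbation $\sum_xv_x$ with uniformly bounded and rapidly decaying terms, and for small $|s|$,
$$\textstyle\sum_x(h_x+sv_x)\quad\mbox{has exactly one ground state, with gap at least }(1-C|s|)\gamma\:.$$
Our second aim is to characterize stability in every dimension for short-range entangled states (Theorems \ref{STAB} and \ref{THERMO}). The two aims are linked by the theorem of De Roeck, Fraas and Carvalho that gapped ground states of chains are short-range entangled \cite{DFC}. That theorem concerns the state alone. It applies equally to the unstable Ising states, so further input on the Hamiltonian is needed.

We take this input from Moretti's construction of localization observables in quantum field theory \cite{Mo}. There, the energy in a region $\Delta$ is not a positive operator. After suitable averaging, however, a quantum energy inequality bounds its negative part by $\eta|\Delta|I$, with $\eta$ as small as one wishes. Adding this correction produces a positive measure, and normalizing by the inverse square root of the energy produces a positive operator-valued measure (POVM).

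We follow this strategy on the lattice, with one change. A correction proportional to the volume cannot control an extensive perturbation. We therefore prove an energy inequality whose correction is $\eta N$, where $N$ counts the excitations, $\eta=K/L$, and $L$ is the averaging length. The energy itself pays for this correction, unless for every $L$ some state in a cube of side $L$ has energy $O(1/L)$ per excitation. Because of the gap, such a state has at least of order $L$ excitations. In one dimension this is a positive density, and it produces a second ground state. When there is no such obstruction, we obtain a decomposition $H=\sum_xk_x$ with $k_x\geq0$, and a POVM
$$\sA(\Delta)=\frac1{\sqrt H}\sum_{x\in\Delta}k_x\frac1{\sqrt H}$$
which controls every local observable annihilating the ground state.

Several other ingredients are borrowed. Hastings \cite{H06} and Kitaev \cite{Ki} observed that smearing in time makes each term of a gapped Hamiltonian annihilate the ground state, although this does not by itself make the terms positive. Averaging over cubes goes back to the sliding method \cite{CLY} and to Knabe's finite-size criterion \cite{Kn}. The passage from a relative form bound to stability, through the spectral flow \cite{HW,BMNS}, follows \cite{BH,MZ,NSY2}.

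\subsection{Structure of this work}

The rest of this section fixes the notation. Section \ref{SEC2} introduces stability, short-range entanglement and normal ordering. Section \ref{SEC3} contains the energy inequality and the positive energy density. Section \ref{SEC4} characterizes stability in arbitrary dimension. Section \ref{SEC5} treats spin chains and gives a counterexample in higher dimensions. Section \ref{SEC6} lists what is left open. Two technical proofs are placed in the appendix.

\subsection{Notions and notations}

\noindent{\bf A. Lattice and observables.} $\gA$ is the quasi-local $C^*$-algebra of identical finite-dimensional spins on $\bZ^d$, and $\gA_Z$ is the subalgebra of $Z\subset\bZ^d$. An operator is {\bf local} if it lies in $\gA_Z$ for some finite $Z$. Distances refer to the maximum norm, $B_r(x)$ is the closed ball, $Z^r$ is the $r$-neighborhood of $Z$, and $\st_z$ is the translation by $z$. The symbol $O(L^{-\infty})$ denotes decay faster than every power. We put
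$$\|A\|_{p,x}:=\|A\|+\sup_{r\geq0}\,(1+r)^p\dist(A,\gA_{B_r(x)})\:,$$
and call $A$ {\bf almost local} if these norms are finite for all $p$. An automorphism $\alpha$ is {\bf almost local} if, for all $p$, all finite $Z$ and all $A\in\gA_Z$,
\begin{equation}\label{LOC}
\dist(\alpha^{\pm1}(A),\gA_{Z^r})\leq C_p|Z|(1+r)^{-p}\|A\|\:.
\end{equation}

\noindent{\bf B. Densities and dynamics.} A {\bf density} is a family $a=(a_x)_{x\in\bZ^d}$ of selfadjoint operators with $\|a\|_p:=\sup_x\|a_x\|_{p,x}<\infty$ for all $p$. It has {\bf range} $r_0$ if $a_x\in\gA_{B_{r_0}(x)}$, and it is {\bf translation invariant} if $a_x=\st_x(a_0)$. A set of densities is {\bf bounded} if each $\|\cdot\|_p$ is bounded on it. Almost local automorphisms map bounded sets to bounded sets. Since the local algebras are finite dimensional, every bounded sequence has a subsequence converging termwise in norm to a density.

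For almost local $A$ we write $[H_a,A]:=\sum_x[a_x,A]$. This series converges absolutely, uniformly on bounded sets of densities, and its sum is almost local. Two densities are {\bf equivalent}, $a\sim b$, if $[H_a,\cdot]=[H_b,\cdot]$.

A {\bf path} is a termwise piecewise continuous map $t\mapsto a(t)$ into a bounded set of densities. It {\bf generates} automorphisms through $\frac d{dt}\alpha_t(A)=\alpha_t(i[H_{a(t)},A])$, $\alpha_0=\mathrm{id}$. We need the following known consequences of the Lieb--Robinson bounds \cite{NSY1,MKN,KS}.

\begin{proposition}\label{LR}
Let the paths $a,a'$ take values in one bounded set and generate $\alpha_t,\alpha'_t$, and let $T>0$. The constants below depend only on that set, on $p$ and, in (a) and (c), on $T$.
\begin{itemize}
\item[(a)] For $|t|\leq T$, $\alpha_t$ satisfies (\ref{LOC}).
\item[(b)] For all $t$, $\|\alpha^{\pm1}_t(A)\|_{p,x}\leq C(1+|t|)^{2p}\|A\|_{2p,x}$.
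\item[(c)] For every $p>d$ there is $q$ such that, for $|t|\leq T$,
$$\|\alpha^{\pm1}_t(A)-\alpha'^{\pm1}_t(A)\|\leq C\|A\|_{q,x}\sum_y\int_{-T}^T\frac{\|a_y(t')-a'_y(t')\|^{1/2}}{(1+|x-y|)^{p}}\,dt'\:.$$
\end{itemize}
\end{proposition}
\begin{proof} Deferred to Appendix \ref{APP}.\end{proof}

\noindent{\bf C. Ground states.} A state $\omega$ is a {\bf ground state} of the density $h$ if
\begin{equation}\label{GS}
\omega(A^*[H_h,A])\geq\gamma\left(\omega(A^*A)-|\omega(A)|^2\right)
\end{equation}
holds with $\gamma=0$ for all local $A$, and hence for all almost local $A$. It is {\bf gapped} if (\ref{GS}) holds with some $\gamma>0$, and the best $\gamma$ is its {\bf gap}. We identify $\gA$ with its image in the GNS representation, whose cyclic vector is $\Omega$. The GNS Hamiltonian $H$ acts as $HA\Omega=[H_h,A]\Omega$ on the core $\cD:=\{A\Omega\,|\,A\mbox{ almost local}\}$, and (\ref{GS}) says that $H\geq\gamma$ on $\Omega^\perp$.

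A {\bf channel} in a finite set $Z$ is a map $\Theta(X)=\sum_jA_j^*XA_j$ with $A_j\in\gA_Z$ and $\sum_jA_j^*A_j=I$. Summing (\ref{GS}) over $j$, we see that every ground state $\varphi$ satisfies
\begin{equation}\label{CH}
\textstyle\sum_x\varphi(\Theta(h_x)-h_x)\geq0\:.
\end{equation}
For translation-invariant $h$, let $e(h)$ be the minimum of $\varphi(h_0)$ over all translation-invariant states. Translation-invariant ground states attain it: apply (\ref{CH}) to the channel which prepares a competing state in a large cube. Conversely, if $h$ has finite range, every minimizer is a ground state \cite[Theorem 6.2.58]{BR}.

\section{Gapped ground states and normal ordering}\label{SEC2}
\subsection{Stability and short-range entanglement}

\begin{definition}
A gapped ground state of $h$ is {\bf stable} if, for every bounded set $\cV$ of densities, there is $s_0>0$ with the following property. For all $v\in\cV$ and $|s|\leq s_0$, the density $h+sv$ has exactly one ground state, and this state is gapped. \hfill$\blacksquare$
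\end{definition}

\begin{definition}
A state $\omega$ is {\bf short-range entangled} if $\omega\circ\alpha$ is a pure product state for some almost local automorphism $\alpha$. \hfill$\blacksquare$
\end{definition}

\begin{theorem}[De Roeck, Fraas, Carvalho \cite{DFC}]\label{SRE}
Let $\omega$ be a gapped ground state, in the sense of (\ref{GS}), of a finite-range density on $\bZ$. Then $\omega\circ\alpha$ is a pure product state for an automorphism $\alpha$ generated in finite time by a path of densities. In particular, $\omega$ is short-range entangled.
\end{theorem}

{\em Until the end of Section \ref{SEC4}, $d$ is arbitrary and $\omega$ is a short-range entangled ground state of a density $h$, with gap $\gamma>0$.} We fix $\alpha$ as in the definition. Let $n^0_x\in\gA_{\{x\}}$ be the projector onto the orthogonal complement of the vector defining $\omega\circ\alpha$ at $x$, and put $n_x:=\alpha(n_x^0)$.

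When translation invariance plays no role, we can apply $\alpha^{-1}$ to all operators and assume $\alpha=\mathrm{id}$. We then say that we work in the {\bf product frame}. In this frame, $\bE_Z:\gA\to\gA_Z$ is the conditional expectation which evaluates $\omega$ on the spins outside $Z$. It obeys $\omega\circ\bE_Z=\omega$ and $\|A-\bE_ZA\|\leq2\dist(A,\gA_Z)$. For finite $Z$ we put $P_Z:=\prod_{x\in Z}(I-n_x)$ and $N_Z:=\sum_{x\in Z}n_x$.

\subsection{Normally ordered densities}

A density $a$ is {\bf normally ordered} if $a_x\Omega=0$ for all $x$. In that case $H_a:=\sum_xa_x$ converges on $\cD$, and $H_aA\Omega=[H_a,A]\Omega$. The density $n$ is normally ordered, and $N:=H_n$ is the {\bf number of excitations}. Inequalities between such operators are meant as quadratic forms on $\cD$.

\begin{lemma}[\cite{H06,Ki}]\label{NO}
The density $h$ is equivalent to a normally ordered density $\tilde h$, and $H_{\tilde h}=H$ on $\cD$.
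\end{lemma}
\begin{proof}
Let $h$ generate $\tau_t$. Fix, for the rest of the paper, a real Schwartz function $f$ with $\int f=1$ whose Fourier transform is supported in $(-\gamma/2,\gamma/2)$. By Proposition \ref{LR}(b), $\tilde h_x:=\int f(t)\tau_t(h_x)dt-\omega(h_x)I$ is a density. The spectral theorem gives $\tilde h_x\Omega=0$. Finally, $\sum_x[\tau_t(h_x),A]=\tau_t([H_h,\tau_{-t}(A)])=[H_h,A]$.
\end{proof}

\begin{lemma}\label{DOM}
For every bounded set of normally ordered densities there is a rapidly decreasing function $w\geq0$ such that each member $a$ satisfies
$$\textstyle\pm a_x\leq\sum_yw(x-y)\,n_y\:,\qquad\mbox{and hence}\qquad\pm H_a\leq\left(\sum_zw(z)\right)N\:.$$
\end{lemma}
\begin{proof}
We work in the product frame. If $b=b^*\in\gA_Z$, $Z$ is finite and $b\Omega=0$, then $bP_Z=0=P_Zb$. Therefore
\begin{equation}\label{BASIC}
\pm b\leq\|b\|(I-P_Z)\leq\|b\|N_Z\:.
\end{equation}
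Moreover, $A\Omega=0$ implies $(\bE_ZA)\Omega=0$ for every $Z$, because $\|(\bE_ZA)\Omega\|^2=\omega((\bE_ZA)^*A)$. Now write
\begin{equation}\label{TELE}
\textstyle a_x=\sum_{j\geq0}a_{x,j}\:,\qquad a_{x,j}:=(\bE_{B_j(x)}-\bE_{B_{j-1}(x)})a_x\:,\qquad B_{-1}(x):=\emptyset\:.
\end{equation}
Each $a_{x,j}\in\gA_{B_j(x)}$ is selfadjoint and annihilates $\Omega$, and $\|a_{x,j}\|=O(j^{-\infty})$ uniformly. By (\ref{BASIC}) we can take $w(z):=\sum_{j\geq|z|}\sup_{a,x}\|a_{x,j}\|$.
\end{proof}

\section{The local energy of a gapped ground state}\label{SEC3}
\subsection{An energy inequality}

In the product frame, define the {\bf local Hamiltonian} of a finite cube $\Lambda$ by
$$\textstyle H_\Lambda:=\sum_x\bE_\Lambda(\tilde h_x)\in\gA_\Lambda\:.$$
The series converges because $\bE_\Lambda(\tilde h_{x,j})=0$ unless $B_j(x)$ meets $\Lambda$. For $A\in\gA_\Lambda$ we have $\langle A\Omega|HA\Omega\rangle=\omega(A^*H_\Lambda A)$. Thus $H_\Lambda$ is the compression of $H$ to $\gA_\Lambda\Omega$, and in particular $H_\Lambda\geq0$. Put $\Lambda_x:=x+\{0,\ldots,L-1\}^d$.

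\begin{proposition}\label{QEI}
There is a rapidly decreasing function $w>0$, independent of $L$, such that for every $L\geq1$
\begin{equation}\label{EQQEI}
h\sim\left(L^{-d}H_{\Lambda_x}+r_x\right)_{x\in\bZ^d}\:,\qquad\pm r_x\leq\frac1L\sum_yw(x-y)\,n_y\:,
\end{equation}
where $r$ is a normally ordered density depending on $L$.
\end{proposition}
\begin{proof}
Decompose $\tilde h$ as in (\ref{TELE}). For $b=\tilde h_{x,j}$ define $\bar b:=L^{-d}\sum_z\bE_{\Lambda_z}(b)$. This is a selfadjoint element of $\gA_{B_j(x)}$ which annihilates $\Omega$. We have $\bE_{\Lambda_z}(b)=b$ for the $(L-2j)_+^d$ cubes containing $B_j(x)$. We have $\bE_{\Lambda_z}(b)=0$ except for the $(L+2j)^d$ cubes meeting $B_j(x)$. Hence
$$\|b-\bar b\|\leq2\|b\|\left[(1+2j/L)^d-(1-2j/L)_+^d\right]\leq C_d\,\frac{(1+j)^d}L\,\|b\|\:.$$
Let $r_x$ be the sum over $j$ of the operators $b-\bar b$. Applying (\ref{BASIC}) to each of them gives the inequality in (\ref{EQQEI}).

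For local $A$, the triple series $L^{-d}\sum_{x,j,z}[\bE_{\Lambda_z}(\tilde h_{x,j}),A]$ converges absolutely. Summing first over $z$ gives $[H_h,A]-[H_r,A]$. Summing first over $x,j$ gives $L^{-d}\sum_z[H_{\Lambda_z},A]$. This proves the equivalence.
\end{proof}

Since $H_{\Lambda_x}\geq0$, the averaged energy density in (\ref{EQQEI}) is bounded below by $-L^{-1}\sum_yw(x-y)n_y$. We put $K:=\sum_zw(z)$, so that the total correction needed to restore positivity is $(K/L)N$.

\subsection{Positive energy densities and the energy POVM}

\begin{definition}
The pair $(h,\omega)$ is {\bf coercive} if $H\geq cN$ for some $c>0$. \hfill$\blacksquare$
\end{definition}

By Lemma \ref{DOM}, this notion does not depend on $\alpha$. Let $\mu_L$ be the largest number such that, in the product frame, $H_{\Lambda_x}\geq\mu_LN_{\Lambda_x}$ for all $x$.

\begin{theorem}\label{POS}
The following conditions are equivalent.
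\begin{itemize}
\item[(a)] $(h,\omega)$ is coercive.
\item[(b)] $\mu_L>K/L$ for some $L$.
\item[(c)] $h\sim k$ for a normally ordered density $k$ with $k_x\geq c\,n_x$ for all $x$ and some $c>0$.
\end{itemize}
If they hold, then for every bounded set of normally ordered densities there is $C$ such that each member $a$ satisfies
\begin{equation}\label{REL}
\pm H_a\leq CH\:.
\end{equation}
If they fail, then for every $L$ there are a cube $\Lambda$ of side $L$ and a unit vector $\psi\in\alpha(\gA_\Lambda)\Omega$ with
\begin{equation}\label{WIT}
\gamma\leq\langle\psi|H\psi\rangle<\frac{2K}L\langle\psi|N\psi\rangle\:.
\end{equation}
\end{theorem}
\begin{proof}
We work in the product frame. Compressing $H\geq cN$ gives $\mu_L\geq c$ for all $L$, so (a) implies (b). Given (b), put
\begin{equation}\label{KK}
k_x:=\frac{H_{\Lambda_x}-\mu_LN_{\Lambda_x}}{L^d}+\Big(r_x+\frac1L\sum_yw(x-y)n_y\Big)+\Big(\mu_L-\frac KL\Big)n_x\:.
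\end{equation}
The first two summands are positive. After summation over $x$, the multiples of each $n_y$ that were added to (\ref{EQQEI}) cancel. This proves (c). Summing (c) over $x$ gives (a).

Under (c) we have $\sum_xk_x=H$ on the core $\cD$, with positive terms. Hence $\sA(\Delta):=\sum_{x\in\Delta}H^{-1/2}k_xH^{-1/2}$ is a POVM on $\Omega^\perp$, with $\sA(\bZ^d)=I$. If $w'$ is the function that Lemma \ref{DOM} assigns to the given bounded set, then
$$\textstyle\pm H^{-1/2}a_xH^{-1/2}\leq c^{-1}\sum_yw'(x-y)\,\sA(\{y\})\:.$$
Summing over $x$ gives (\ref{REL}).

If (b) fails, then for every $L$ the operator $H_\Lambda-(2K/L)N_\Lambda$ has a negative expectation value in some $\psi\in\gA_\Lambda\Omega$, for some cube $\Lambda$ of side $L$. This operator annihilates $\Omega$. We may therefore take $\psi$ normalized and orthogonal to $\Omega$, and (\ref{WIT}) follows.
\end{proof}

\begin{remark}\label{UNIF}
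The construction is uniform. If $\tilde h$ varies in a bounded set, while the coercivity constant and the constants in (\ref{LOC}) are fixed, then one value of $L$ serves in (\ref{KK}), and $k$ varies in a bounded set. \hfill$\blacksquare$
\end{remark}

\subsection{Uniqueness of the ground state}

\begin{proposition}\label{UNIQ}
If $(h,\omega)$ is coercive, then $\omega$ is the only ground state of $h$.
\end{proposition}
\begin{proof}
We work in the product frame, with $k$ as in Theorem \ref{POS}(c). Let $\varphi$ be a ground state, let $\Lambda:=B_R(0)$, and put $m(R):=\varphi(N_\Lambda)$. The map $\Theta:=\bE_{\bZ^d\setminus\Lambda}$ is the channel which resets the spins of $\Lambda$ to the state $\omega$. By (\ref{CH}),
$$c\,m(R)\leq\sum_{x\in\Lambda}\varphi(k_x)\leq\sum_{x\in\Lambda}\varphi(\Theta(k_x))+\sum_{x\notin\Lambda}\varphi(\Theta(k_x)-k_x)\:.$$
Insert the decomposition (\ref{TELE}) on the right. The term with indices $(x,j)$ vanishes unless $B_j(x)$ meets both $\Lambda$ and its complement. In that case (\ref{BASIC}) bounds it by $2\|k_{x,j}\|\varphi(N_{B_j(x)})$, and every $y\in B_j(x)$ satisfies $\big||y|-R\big|\leq2j$. Consequently,
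$$\textstyle m(R)\leq\sum_yw'(|y|-R)\,\varphi(n_y)$$
with a rapidly decreasing function $w'$ on $\bZ$ which does not depend on $R$. Sum over $T\leq R<2T$. Since $m$ is nondecreasing and $\varphi(n_y)\leq1$, we obtain
$$m(T)\leq CT^{-1}m(3T)+O(T^{-\infty})\:.$$
Iterating $d+1$ times and using $m(R)\leq(2R+1)^d$ shows that $m(T)\to0$. Thus $\varphi(n_y)=0$ for all $y$, that is, $\varphi=\omega$.
\end{proof}

\section{Stability of the gap in arbitrary dimension}\label{SEC4}
\subsection{Coercivity is necessary and sufficient}

\begin{theorem}\label{STAB}
The state $\omega$ is stable if and only if $(h,\omega)$ is coercive. More precisely:
\begin{itemize}
\item[(a)] Let $(h,\omega)$ be coercive and $\cV$ bounded. There are $s_0,C>0$ such that, for $v\in\cV$ and $|s|\leq s_0$, the density $h+sv$ has exactly one ground state $\omega_s$, with gap at least $(1-C|s|)\gamma\geq\gamma/2$. Moreover $\omega_s=\omega\circ\beta_s$, with $\beta_s$ generated by a path, and $(h+sv,\omega_s)$ is coercive. All bounds are uniform in $v$ and $s$.
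\item[(b)] If $(h,\omega)$ is not coercive, then for every $\epsilon>0$ there are a finite set $Z$ and $0<s\leq\epsilon$ such that $\omega$ is a ground state of $h-s1_Zn$ which is not gapped.
\end{itemize}
\end{theorem}
\begin{proof}
(a) We enlarge $\cV$ so that it is closed under a change of sign and under setting terms to zero. It then suffices to consider $0\leq s\leq1$. Let $h+sv$ generate $\tau^s_t$. Put $F(t):=\int_t^\infty f$ for $t>0$ and $F(t):=-\int_{-\infty}^tf$ for $t<0$, and define
$$\cS_s(A):=\int f(t)\tau_t^s(A)\,dt\:,\qquad b_x(s):=\int F(t)\tau_t^s(v_x)\,dt\:.$$
Since $F'=\delta-f$, integration by parts gives
\begin{equation}\label{FLOW}
v_x+i[H_{h+sv},b_x(s)]=\cS_s(v_x)\:.
\end{equation}
Let the path $-b(s)$ generate $\beta_s$, and put
$$\ell_x(s):=\beta_s(\cS_s(v_x))-\omega\big(\beta_s(\cS_s(v_x))\big)I\:.$$
By Proposition \ref{LR}, the densities $b(s)$ and $\ell(s)$ lie in a bounded set independent of $v$ and $s$. Let $C$ be the constant in (\ref{REL}) for the normally ordered members of this set, and let $s_0:=\min\{1,1/(4C)\}$. We claim that, for $s\leq s_0$,
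\begin{equation}\label{CLAIM}
\ell(s)\mbox{ is normally ordered}\:,\qquad\beta_s(h+sv)\sim h':=\tilde h+\int_0^s\ell(\sigma)\,d\sigma\:.
\end{equation}

Suppose first that $v$ has finitely many nonzero terms, and let $V:=\sum_xv_x$. Then $\tau^s_t$ is implemented by $H+sV$. Also $\beta_s(A)=U_s^*AU_s$, where $U_s'=i\sum_xb_x(s)U_s$ and $U_0=I$. By (\ref{FLOW}), $U_s$ preserves the domain of $H$, and
\begin{equation}\label{GG}
G_s:=U_s^*(H+sV)U_s=H+\int_0^s\beta_\sigma(\cS_\sigma(V))\,d\sigma\:.
\end{equation}
This gives the equivalence in (\ref{CLAIM}).

Let $\gamma(s)$ be the difference of the two lowest min-max values of $G_s$. It is continuous, since $V$ is bounded. Let $[0,s_1]$ be the largest initial subinterval of $[0,s_0]$ on which $\gamma(s)\geq\gamma/2$. On this interval $G_s$ has a ground-state projector $\Pi_s$, which has rank one and is differentiable in $s$. By the choice of $f$, it commutes with every $\beta_s(\cS_s(v_x))$, and hence with $G_s'$. Differentiating $[G_s,\Pi_s]=0$ gives $[G_s,\Pi'_s]=0$. Now $\Pi'_s$ is off-diagonal with respect to $\Pi_s$, so the gap forces $\Pi'_s=0$.

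Thus $\Omega$ is the ground vector of $G_s$, and $\ell(s)$ is normally ordered, for all $s\leq s_1$. By (\ref{REL}) and (\ref{GG}),
$$G_s-\langle\Omega|G_s\Omega\rangle I\geq(1-Cs)H\:.$$
Hence $\gamma(s_1)\geq3\gamma/4$, and continuity gives $s_1=s_0$. This proves (\ref{CLAIM}) for finitely supported $v$.

For general $v$, keep only the terms with $|x|\leq R$ and let $R\to\infty$. By Proposition \ref{LR}(b),(c) and dominated convergence, the densities $b(s)$, $\ell(s)$ and $\beta_s(h+sv)$ converge termwise within bounded sets. Therefore (\ref{CLAIM}) passes to the limit.

By (\ref{REL}), $H_{h'}\geq(1-Cs)H$. So $\omega$ is a ground state of $h'$ with gap at least $(1-Cs)\gamma$, and $(h',\omega)$ is coercive. By Proposition \ref{UNIQ}, $h'$ has no other ground state. Transporting these statements by $\beta_s$ proves (a).

(b) Since $H\geq\epsilon N$ fails, $H\geq\epsilon\sum_{x\in Z}n_x$ fails for some finite $Z$. Let $s$ be the largest number with $H-s\sum_{x\in Z}n_x\geq0$. Then $0<s\leq\epsilon$, and $\omega$ is a ground state of $h-s1_Zn$. The operator $\sum_{x\in Z}n_x$ is bounded and annihilates $\Omega$, so a gap would allow us to increase $s$.
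\end{proof}

\subsection{A thermodynamic criterion}

\begin{theorem}\label{THERMO}
Let $h$ and $\omega$ be translation invariant.
\begin{itemize}
\item[(a)] If $\omega$ is stable, then $s\mapsto e(h+sv)$ is smooth near $0$ for every translation-invariant density $v$.
\item[(b)] If $\omega$ is not stable, there are $c>0$ and a translation-invariant, normally ordered density $\bar n$ with $\bar n_x\geq0$ such that, for all small $s>0$,
\begin{equation}\label{SING}
e(h+s\bar n)=e(h)\:,\qquad e(h-s\bar n)\leq e(h)-c\,s^d\:.
\end{equation}
\end{itemize}
In particular, $\omega$ is stable if and only if $s\mapsto e(h+sv)$ is $d$ times differentiable at $0$ for every translation-invariant density $v$.
\end{theorem}
\begin{proof}
(a) By uniqueness, $\omega_s$ is translation invariant, so $e(h+sv)=\omega_s(h_0+sv_0)$. Iterate Duhamel's formula
$$\partial_s\tau^s_t(A)=\int_0^t\tau^s_{t'}\big(i[H_v,\tau^s_{t-t'}(A)]\big)\,dt'$$
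and use Proposition \ref{LR}(b). All $s$-derivatives of $\tau_t^s(v_x)$ grow at most polynomially in $t$ in every norm $\|\cdot\|_{p,x}$. Hence $b(s)$ is smooth in every norm $\|\cdot\|_p$. For a smooth family of almost local operators $A_s$ we have $\frac d{ds}\omega_s(A_s)=\omega_s(A'_s-i[H_{b(s)},A_s])$. The right-hand side has the same form as $\omega_s(A_s)$, so (a) follows by induction.

(b) We first construct $\bar n$. The densities $n^{(z)}_x:=\st_{-z}(n_{x+z})$, $z\in\bZ^d$, are normally ordered and form a bounded set. Lemma \ref{DOM} gives $H_{n^{(z)}}\leq C_0N$ for all $z$. Conjugating by translations gives $N\leq C_0H_{n^{(z)}}$ for all $z$. Average $n^{(z)}$ over $z\in B_R(0)$, and let $\bar n$ be a termwise limit point as $R\to\infty$. It is positive, normally ordered and translation invariant, and $N\leq C_0H_{\bar n}$. Positivity and $\omega(\bar n_0)=0$ give the first relation in (\ref{SING}).

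By Theorem \ref{STAB}, $(h,\omega)$ is not coercive. Take $\Lambda$ and $\psi$ as in (\ref{WIT}), and put $s_L:=4KC_0/L$ and $a:=h-s_L\bar n$. Write $\psi=U\Omega$ with a unitary $U\in\alpha(\gA_\Lambda)$. Then
\begin{equation}\label{GAIN}
\textstyle\sum_x\omega(U^*a_xU-a_x)=\langle\psi|(H-s_LH_{\bar n})\psi\rangle\leq-\langle\psi|H\psi\rangle\leq-\gamma\:.
\end{equation}
By (\ref{LOC}), the terms with $x$ outside the cube $\Lambda^{2L}$, of side $5L$, contribute $O(L^{-\infty})$. By (\ref{LOC}) and the polar decomposition, there is a unitary $W\in\gA_{\Lambda^L}$ with $\|U-W\|=O(L^{-\infty})$.

The translates of $W$ by $5L\bZ^d$ have disjoint supports. Applying all of them to $\omega$ produces a periodic state $\varphi$. For $x\in\Lambda^{2L}$, the ball $B_L(x)$ meets none of these supports except that of $W$ itself. Therefore $\varphi(a_x)=\omega(U^*a_xU)+O(L^{-\infty})$. Average $\varphi$ over a period, and use (\ref{GAIN}) and $\omega(a_0)=e(h)$. This gives
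$$e(h-s_L\bar n)\leq e(h)-(5L)^{-d}\gamma+O(L^{-\infty})\:.$$
Since $e(h-s\bar n)$ is nonincreasing in $s$, the second relation in (\ref{SING}) follows.

Finally, a function satisfying (\ref{SING}) has no Taylor expansion of order $d$ at $0$. This proves the last assertion.
\end{proof}

\section{Stability of the gap of quantum spin chains}\label{SEC5}
\subsection{Translation-invariant chains}

We can now prove the main result.

\begin{theorem}\label{CHAIN}
Let $h$ be a translation-invariant density of finite range on $\bZ$. Suppose that $h$ has exactly one translation-invariant ground state $\omega$, and that $\omega$ has gap $\gamma>0$.
\begin{itemize}
\item[(a)] $\omega$ is the only ground state of $h$, and it is stable. For every bounded set $\cV$ of densities there are $s_0,C>0$ such that, for $v\in\cV$ and $|s|\leq s_0$, the density $h+sv$ has exactly one ground state, with gap at least $(1-C|s|)\gamma\geq\gamma/2$.
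\item[(b)] $h$ is equivalent to a translation-invariant density $k$ which is frustration-free, that is, $k_x\geq0$ and $\omega(k_x)=0$.
\item[(c)] For every $r_0$ there are $M_0,s_0,\gamma'>0$ with the following property. Let $M\geq M_0$ and $|s|\leq s_0$, and let $v$ be a density on the ring $\bZ/M\bZ$ with range $r_0$ and $\|v_x\|\leq1$. Then $\sum_{x\in\bZ/M\bZ}(h_x+sv_x)$ has a simple lowest eigenvalue, separated from the rest of the spectrum by at least $\gamma'$.
\end{itemize}
\end{theorem}
\begin{proof}
(a) By Theorem \ref{SRE}, the results of Sections \ref{SEC3} and \ref{SEC4} apply. Suppose that $\omega$ is not stable, and take $\bar n$ from Theorem \ref{THERMO}. Let $\varphi_s$ be a translation-invariant state attaining $e(h-s\bar n)$. By (\ref{SING}) with $d=1$,
$$e(h)-s\varphi_s(\bar n_0)\leq\varphi_s(h_0)-s\varphi_s(\bar n_0)\leq e(h)-cs\:.$$
Any weak-$*$ limit point $\varphi$ as $s\to0^+$ therefore satisfies $\varphi(h_0)=e(h)$ and $\varphi(\bar n_0)\geq c$. It is a translation-invariant ground state, and it differs from $\omega$ because $\omega(\bar n_0)=0$. This contradicts the hypothesis. So $\omega$ is stable, and Theorem \ref{STAB} gives the remaining statements.

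(b) Take $k$ from Theorem \ref{POS}(c). Its translates are positive, normally ordered and equivalent to $h$. The same is true of a termwise limit point of their averages over growing intervals, and this limit is translation invariant.

(c) The proof is given in Appendix \ref{APP}.
\end{proof}

\begin{corollary}
Fix the spin dimension and the range. In the finite-dimensional space of translation-invariant densities on $\bZ$, those having a unique ground state, which is gapped, form an open set. The gap is a continuous function on this set.
\end{corollary}
\begin{proof}
Openness and lower semicontinuity follow from Theorem \ref{CHAIN}(a), with $\cV$ the unit ball. Upper semicontinuity follows from uniqueness, because (\ref{GS}) is preserved when $h$, $\omega$ and $\gamma$ converge.
\end{proof}

\subsection{Chains without translation invariance}

For inhomogeneous chains, such as quasi-periodic ones, the appropriate hypothesis is uniqueness for all limits of translates.

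\begin{theorem}
Let $h$ be a density of range $r_0$ on $\bZ$ with a gapped ground state $\omega$. Suppose that every termwise limit of translates of $h$ has only one ground state. Then $\omega$ is stable.
\end{theorem}
\begin{proof}
Suppose not. By Theorems \ref{SRE}, \ref{POS} and \ref{STAB}, for each $L$ there is $\psi$ as in (\ref{WIT}). The numbers $\langle\psi|n_x\psi\rangle\in[0,1]$ vanish outside an interval of length $L$. Hence $\langle\psi|H\psi\rangle<2K$. Moreover, with $\delta:=\gamma/(4K)$, at least $\delta L$ sites satisfy $\langle\psi|n_x\psi\rangle\geq\delta$.

Let $R:=\lfloor\sqrt L\rfloor$. Let $\epsilon(x)\geq0$ be the largest amount by which a channel in $B_R(x)$ can lower the energy of $\psi$. If the centers $x$ belong to one residue class modulo $2R+2r_0+1$, no term of $h$ meets two of the balls. The energy changes of the corresponding channels therefore add. Since the energy cannot become negative,
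$$\textstyle\sum_x\epsilon(x)\leq2K(2R+2r_0+1)\:.$$
It follows that some site $x_L$ has both $\langle\psi|n_{x_L}\psi\rangle\geq\delta$ and $\epsilon(x_L)=O(L^{-1/2})$.

Translate $x_L$ to the origin. Along a subsequence, the translates of $h$, of $\omega$, of the state $\psi$ and of the operator $n_{x_L}$ converge to limits $h^\infty$, $\omega^\infty$, $\varphi$ and $n^\infty$. The state $\omega^\infty$ is a ground state of $h^\infty$. It differs from $\varphi$, because $\omega^\infty(n^\infty)=0$ and $\varphi(n^\infty)\geq\delta$.

The state $\varphi$ satisfies (\ref{CH}) for $h^\infty$ and every channel. Let $A$ be local. Differentiating (\ref{CH}) along conjugations by $e^{itA^*A}$ gives $\varphi([H_{h^\infty},A^*A])=0$. Differentiating along the semigroup generated by $X\mapsto A^*XA-\frac12(A^*AX+XA^*A)$ gives
$$\varphi(A^*[H_{h^\infty},A])-\tfrac12\varphi([H_{h^\infty},A^*A])\geq0\:.$$
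So $\varphi$ is a second ground state of $h^\infty$, contrary to the hypothesis.
\end{proof}

\subsection{The role of the dimension}

Theorem \ref{CHAIN} does not extend to $d\geq2$. To see this we use a theorem of T\"orm\"a \cite{To}. It provides a one-dimensional cellular automaton which fixes a constant ({\em blank}) configuration, has no other invariant probability measure, and is not nilpotent. The last property means that no iterate maps all configurations to the blank one.

\begin{proposition}
For every $d\geq2$ there is a translation-invariant density $h$ of finite range with the following properties.
\begin{itemize}
\item[(a)] $h$ has exactly one translation-invariant ground state, which is a gapped product state.
\item[(b)] For $0<s<1$, the finite-range density $h-sn$ has no translation-invariant gapped ground state.
\end{itemize}
\end{proposition}
\begin{proof}
Let $d=2$. Use the symbols of the automaton as an orthonormal basis at each site, and read the second coordinate as time. Let $h_x$ be the projector onto the patterns which violate the update rule at $x$. The blank product state $\omega$ is a ground state, and $n_x$ projects onto the non-blank symbols.

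(a) A translation-invariant ground state has zero energy. Its distribution on a row is therefore invariant under the automaton, and so it is blank. A non-blank configuration with finite support violates the rule in its earliest non-blank row. Hence the gap of $\omega$ is at least $1$.

(b) By non-nilpotency and compactness, some non-blank configuration on $\bZ^2$ obeys the rule everywhere. It is a second ground state. By Proposition \ref{UNIQ}, $(h,\omega)$ is not coercive, so $\omega$ is not a ground state of $h-sn$.

The diagonal one-site projectors commute with all terms of $h-sn$. By (\ref{GS}), they have zero variance in any gapped ground state. A translation-invariant gapped ground state would thus be a constant configuration. A non-blank constant configuration violates the rule everywhere, since it would otherwise define a second invariant measure. Its energy per site is $1-s>0$, which is not minimal.

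For $d>2$, use the same terms in each layer, and add projectors penalizing unequal neighbors in the remaining directions. The argument is unchanged.
\end{proof}

\section{Conclusions and outlook}\label{SEC6}

For a short-range entangled gapped ground state, stability is equivalent to the existence of a positive energy density which dominates the density of excitations. In the translation-invariant case, failure of this property forces a phase transition of order at most $d$. In one dimension such a transition requires a second ground state. This is why uniqueness and the gap suffice for spin chains.

Three questions are not settled here. First, the counterexample in $d\geq2$ has additional ground states which are not translation invariant. We do not know whether uniqueness among {\em all} ground states implies stability in higher dimensions. Second, the energy inequality uses the product frame, so it does not cover topologically ordered states, where a cube may carry a net anyonic charge. Third, we have not treated symmetry-breaking chains under symmetric perturbations, for which $N$ would have to count domain walls as well.

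\appendix
\section{Appendix: Deferred technical proofs}\label{APP}

\noindent{\bf Proof of Proposition \ref{LR}.} Write $a_x=\sum_ja_{x,j}$ with $a_{x,j}\in\gA_{B_j(x)}$ and $\|a_{x,j}\|=O(j^{-\infty})$, using partial traces. The existence of $\alpha_t$ and statement (a) follow from the Lieb--Robinson bound with the decay functions $(1+r)^{-p}$ \cite{NSY1}.

For (c), apply Duhamel's formula. Its integrand is a sum of commutators $[a_y-a'_y,B]$, where $B$ is an evolved copy of $A$. Each is bounded by $2\|a_y-a'_y\|\|A\|$ and, by (a), also by $C\|A\|_{q,x}(1+|x-y|)^{-2p}$. Take the geometric mean of the two bounds.

For (b), we truncate the range as in \cite{MKN}. Let $\|A\|_{2p,x}\leq1$, $r\geq1$ and $R:=\lfloor\sqrt r\rfloor$. Approximate $A$ within $r^{-p}$ by $A'\in\gA_{B_R(x)}$. Let $\alpha^R_t$ be generated by the terms with $j\leq R$. The exponential Lieb--Robinson bound \cite{HK}, with decay rate $1/(2R)$, gives
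$$\|[\alpha^R_t(A'),B]\|\leq CR^d\|B\|\exp\big(C|t|-\dist(B_R(x),Z)/(2R)\big)\:,\qquad B\in\gA_Z\:,$$
with $C$ independent of $R$. The same bound holds for the evolution between any two intermediate times. For $|t|\leq c\sqrt r$ with $c$ small, $\alpha^R_t(A')$ is therefore within $O(r^{-\infty})$ of $\gA_{B_r(x)}$. The omitted terms have $j>R$ and norm $O(j^{-\infty})$. Duhamel's formula and the same bound thus give $\|\alpha_t(A')-\alpha_t^R(A')\|=O(r^{-\infty})$. For $|t|>c\sqrt r$, the trivial bound suffices. The inverse is treated in the same way. \hfill$\Box$
\bigskip

\noindent{\bf Proof of Theorem \ref{CHAIN}(c).} Extend $v$ periodically to $\bZ$, and rename $h+sv$ and $\omega_s$ as $h$ and $\omega$. By uniqueness, $\omega$ is $M$-periodic. By Theorems \ref{SRE} and \ref{STAB}, $(h,\omega)$ is coercive, and $\omega\circ\alpha=\omega_0$ is a product state for an automorphism $\alpha$ generated by a path $g$. After composing with one-site rotations, we may assume that $\omega_0$ is translation invariant. All bounds below are uniform in $M$, $v$ and $s$, and $\approx$ denotes equality up to $O(M^{-\infty})$.

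{\em Step 1: a periodic automorphism.} Let $g^M$ be the $M$-periodic path which agrees with $g$ for $0\leq x<M$. Let $g'$ agree with $g$ for $x\geq0$, and put $g'_x:=\st_{-M}(g_{x+M})$ for $x<0$. These paths generate automorphisms $\alpha^M$ and $\alpha'$.

By Proposition \ref{LR}(c) and periodicity, $\omega(\alpha'(n^0_x))=O(|x|^{-\infty})$. The pure state $\omega\circ\alpha'$ is thus given by a vector $\xi$ in the GNS space of $\omega_0$, whose cyclic vector we call $\Omega_0$. For large $r$, the normalized projection $\xi_r$ of $\xi$ onto $\gA_{B_r(0)}\Omega_0$ obeys $\|\xi-\xi_r\|=O(r^{-\infty})$. As in \cite{KSY}, we rotate each $\xi_r$ into the next. This gives unitaries $u_r\in\gA_{B_r(0)}$ with $u_r\Omega_0=\xi_r$ and $\|u_{r+1}-u_r\|=O(r^{-\infty})$.

Put $u:=u_{\lfloor M/100\rfloor}$. Let $\theta$ be the automorphism which acts as $A\mapsto uAu^*$ near the origin and is repeated with period $M$. Define $\hat\alpha:=\alpha^M\circ\theta$ and $\hat n_x:=\hat\alpha(n_x^0)$. The density $\hat n$ is periodic and lies in a fixed bounded set. Since $g^M=g'$ on $[-M,M)$, for $|x|\leq M/2$ we have
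$$\omega(\hat n_x)\approx\langle\xi|un^0_xu^*\xi\rangle\approx0\:.$$
By periodicity $\omega(\hat n_x)\approx0$ for all $x$. Consequently $\omega\circ\hat\alpha\approx\omega_0$ in norm on every interval of length $M$.

{\em Step 2: a periodic positive density.} In the product frame of $\alpha$, for $0\leq x<M$ and $Z:=B_M(x)$, put $\check n_x:=(I-P_Z)\,\bE_Z(\hat n_x)\,(I-P_Z)$. Since $\|\bE_Z(\hat n_x)P_Z\|\leq\|\hat n_x\Omega\|\approx0$, we have $\check n_x\approx\hat n_x$. Return to the original frame and extend $\check n$ periodically. It is normally ordered and lies in a fixed bounded set.

By (\ref{REL}), $(h-c\check n,\omega)$ is coercive for a fixed $c>0$. Theorem \ref{POS} and Remark \ref{UNIF} give $h\sim k+c\check n$, where $k$ is positive, normally ordered and in a fixed bounded set. Averaging over the translations in $M\bZ$ makes $k$ periodic.

{\em Step 3: passage to the ring.} For a periodic density $a$, let $a^\circ_x$ be the normalized partial trace of $a_x$ onto $B_{M/100}(x)$, regarded as an operator on the ring. This operation preserves positivity. Let $H^\circ$ be the Hamiltonian of the ring. Since $h\sim k+c\check n$, the operator $H^\circ-\sum_x(k_x^\circ+c\check n^\circ_x)$ commutes with every one-site unitary up to $O(M^{-\infty})$. Averaging over these unitaries, one site at a time, gives a number $E$ with
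$$\textstyle H^\circ-EI\approx\sum_x(k^\circ_x+c\,\hat n_x^\circ)\:.$$
The path $(g^M)^\circ$ generates an automorphism $A\mapsto W_1AW_1^*$ of the ring algebra. Put $W:=W_1u$, and let $\Psi$ be the image under $W$ of the product vector defining $\omega_0$ on the ring. The Lieb--Robinson bounds hold on the ring as well as on the line. We compare both evolutions with the one restricted to an arc of length $M/2$ around $x$. Together with Step 1, this gives
$$\hat n_x^\circ\approx Wn_x^0W^*\:,\qquad\langle\Psi|k_x^\circ\Psi\rangle\approx\omega_0(\hat\alpha^{-1}(k_x))\approx\omega(k_x)=0\:.$$
Therefore $\langle\Psi|(H^\circ-EI)\Psi\rangle\approx0$, whereas
$$H^\circ-EI\geq c\,(I-|\Psi\rangle\langle\Psi|)-O(M^{-\infty})\:.$$
By the min-max principle, for large $M$ the lowest eigenvalue is simple and the gap is at least $c/2$. \hfill$\Box$

\begin{thebibliography}{99}
\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, Automorphic equivalence within gapped phases of quantum lattice systems, Commun. Math. Phys. 309 (2012) 835.
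\bibitem{BR} O. Bratteli, D. W. Robinson, {\em Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer (1997).
\bibitem{BH} S. Bravyi, M. B. Hastings, A short proof of stability of topological order under local perturbations, Commun. Math. Phys. 307 (2011) 609.
\bibitem{BHM} S. Bravyi, M. B. Hastings, S. Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. 51 (2010) 093512.
\bibitem{CLY} J. G. Conlon, E. H. Lieb, H.-T. Yau, The $N^{7/5}$ law for charged bosons, Commun. Math. Phys. 116 (1988) 417.
\bibitem{DFC} W. De Roeck, M. Fraas, B. de O. Carvalho, Pure gapped ground states of spin chains are short-range entangled, arXiv preprint (2025).
\bibitem{DS} W. De Roeck, M. Salmhofer, Persistence of exponential decay and spectral gaps for interacting fermions, Commun. Math. Phys. 365 (2019) 773.
\bibitem{FP} J. Fr\"ohlich, A. Pizzo, Lie--Schwinger block-diagonalization and gapped quantum chains, Commun. Math. Phys. 375 (2020) 2039.
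\bibitem{H06} M. B. Hastings, Solving gapped Hamiltonians locally, Phys. Rev. B 73 (2006) 085115.
\bibitem{H19} M. B. Hastings, The stability of free Fermi Hamiltonians, J. Math. Phys. 60 (2019) 042201.
\bibitem{HK} M. B. Hastings, T. Koma, Spectral gap and exponential decay of correlations, Commun. Math. Phys. 265 (2006) 781.
\bibitem{HW} M. B. Hastings, X.-G. Wen, Quasiadiabatic continuation of quantum states, Phys. Rev. B 72 (2005) 045141.
\bibitem{KS} A. Kapustin, N. Sopenko, Local Noether theorem for quantum lattice systems and topological invariants of gapped states, J. Math. Phys. 63 (2022) 091903.
\bibitem{KSY} A. Kapustin, N. Sopenko, B. Yang, A classification of invertible phases of bosonic quantum lattice systems in one dimension, J. Math. Phys. 62 (2021) 081901.
\bibitem{Ki} A. Kitaev, Anyons in an exactly solved model and beyond, Ann. Phys. 321 (2006) 2, Appendix D.
\bibitem{Kn} S. Knabe, Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets, J. Stat. Phys. 52 (1988) 627.
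\bibitem{MKN} T. Matsuta, T. Koma, S. Nakamura, Improving the Lieb--Robinson bound for long-range interactions, Ann. Henri Poincar\'e 18 (2017) 519.
\bibitem{MZ} S. Michalakis, J. P. Zwolak, Stability of frustration-free Hamiltonians, Commun. Math. Phys. 322 (2013) 277.
\bibitem{Mo} V. Moretti, Spatial localization of relativistic quantum systems: the commutativity requirement and the locality principle. Part II: a model from local QFT, arXiv:2604.04173.
\bibitem{NSY1} B. Nachtergaele, R. Sims, A. Young, Quasi-locality bounds for quantum lattice systems. I, J. Math. Phys. 60 (2019) 061101.
\bibitem{NSY2} B. Nachtergaele, R. Sims, A. Young, Stability of the bulk gap for frustration-free topologically ordered quantum lattice systems, Lett. Math. Phys. 114 (2024) 24.
\bibitem{To} I. T\"orm\"a, A uniquely ergodic cellular automaton, J. Comput. System Sci. 81 (2015) 415.
\bibitem{Ya} D. A. Yarotsky, Ground states in relatively bounded quantum perturbations of classical lattice systems, Commun. Math. Phys. 261 (2006) 799.
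\bibitem{YL} C. Yin, A. Lucas, Prethermalization and the local robustness of gapped systems, Phys. Rev. Lett. 131 (2023) 050402.
\end{thebibliography}

\end{document}
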